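\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{Classification of zero-drift reflected random walks on the octant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify partially homogeneous random walks on $\Z_+^3$, with bounded jumps and zero interior drift, as transient, null recurrent, or positive recurrent, and we find the tail exponent of the return time. Beyond irreducibility and non-degeneracy, we assume only that none of three explicit edge indices equals~$1$. In contrast to the quadrant, the answer is not determined by the covariance and the reflection vectors of the faces. An edge of index greater than~$1$ carries a current, defined through a possibly infinite invariant measure, and a single outward current forces the walk to escape along an axis at a superdiffusive rate. When no current points outward, the classification is given by the degree of a homogeneous harmonic function whose conditions on the edges are dictated by the currents. The critical values of this degree are included.
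\end{abstract}

\noindent{\em Key words:} Reflected random walk; octant; zero drift; recurrence classification; passage times; oblique derivative problem.

\noindent{\em AMS Subject Classification:} 60J10 (Primary); 60G50, 60K25, 35J25 (Secondary).

\tableofcontents

\section{Introduction}

\subsection{Overview}

A network of $d$ queues is often described by a Markov chain on $\Z_+^d$ whose increment law depends only on those coordinates that are close to zero. The first question about such a \emph{partially homogeneous} walk is whether it is transient, null recurrent, or positive recurrent. For non-zero interior drift, generic walks with $d\le3$ were classified in the 1970s~\cite{men74,mm79}. For zero interior drift, a general classification has been available only for $d\le2$~\cite{fmm92,afm,aim,cmw}. Da~Costa, Menshikov \& Wade~\cite[\S1.3]{cmw} point out that the zero-drift problem is unresolved already for $d=3$.

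We solve that problem for walks with bounded jumps, outside one explicit hypersurface of parameters for each of the three edges of the octant.

In the quadrant, the covariance and the two reflection vectors determine an index that decides the classification, and the transitions near the corner are irrelevant. The corresponding statement for the octant is false, for the following heuristic reason. Near an edge, the two transversal coordinates perform a zero-drift walk in a quadrant, of index $\alpha$, say. If $0<\alpha<2$, this walk visits its corner about $n^{\alpha/2}$ times in $n$ steps. Each visit displaces the third coordinate, and for $\alpha>1$ these displacements outweigh the diffusive fluctuations. The edge then carries the walk towards the origin or away from it. This happens as soon as $\alpha>1$, although the transversal walk becomes ergodic only for $\alpha>2$.

The general result is Theorem~\ref{thm:main}. We begin with an example.

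\subsection{A motivating example}

Let $e_1,e_2,e_3$ be the standard basis, $\one=(1,1,1)$, and $\|\cdot\|$ the maximum norm. Fix $b>0$, and let $\{i,j,k\}=\{1,2,3\}$. Consider the nearest-neighbour walk $Z$ on $\Z_+^3$ that chooses its step from $z$ with probabilities proportional to the following weights.
\begin{itemize}
\item If no coordinate of $z$ is zero, all six steps have equal weight.
\item If only $z_i$ is zero, the steps $e_i,-e_j,-e_k$ have weights $1,2,2$.
\item If $z_i=z_j=0<z_k$, the steps $e_i,e_j,-e_k,e_k$ have weights $1,1,1,b$.
\item At the origin, the steps $e_1,e_2,e_3$ have equal weight.
\end{itemize}

\begin{theorem}\label{thm:example}
If $b<5$, then $Z$ is positive recurrent. If $b>5$, then $Z$ is transient: almost surely $Z_n/\|Z_n\|$ converges to one of $e_1,e_2,e_3$, and
\[ \lim_{n\to\infty}\frac{\log\|Z_n\|}{\log n}=\frac2\pi\arctan2=0.7048\ldots \]
\end{theorem}

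The parameter $b$ affects neither the interior nor the faces. Moreover, all the one- and two-dimensional induced chains of this walk are null recurrent, so the classical method of averaging over ergodic induced chains cannot detect the transition.

\subsection{Remarks on the literature}

Induced chains, and the drifts obtained from their stationary distributions, are due to Malyshev and Menshikov~\cite{men74,mm79}; see also~\cite{fmm}. Our edge current extends their induced drift to certain null-recurrent chains. Sub-ballistic motion driven by a null-recurrent induced chain appears, for walks on strips, in work of Hryniv \emph{et al.}~\cite{hmmw}.

Zero-drift walks in the quadrant were classified under maximal homogeneity in~\cite{fmm92,afm}, and their passage-time moments were found in~\cite{aim}. Partial homogeneity was treated by Menshikov \& Petritis~\cite{mp} under a left-continuity assumption, and in general (apart from the critical case) in~\cite{cmw}, which is the closest predecessor of this paper. In higher dimensions there are sufficient conditions based on quadratic Lyapunov functions~\cite{fayolle,fmm}, and results for special models. In particular, Popov~\cite{popov} recently classified critically loaded Jackson networks in every dimension, using their product-form invariant measure.

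The planar index comes from Varadhan \& Williams~\cite{vw}. For reflected Brownian motion in a wedge, Williams showed that the semimartingale property is lost at $\alpha=1$~\cite{w85}, and that the inverse local time at the apex is stable of index $\alpha/2$~\cite{w87}. Edges with $\alpha>1$ therefore lie outside the theory of semimartingale reflected Brownian motion in orthants~\cite{tw}. Kwon \& Williams~\cite{kw} defined an index for \emph{smooth} cones through an eigenvalue problem, and we use their idea in \S\ref{sec:harmonic}. We also borrow powers of planar harmonic functions as Lyapunov functions from~\cite{aim,cmw}, and our face correctors are a variant of the Fredholm construction of~\cite{mp}.

\section{Model and main results}

\subsection{The walk, its faces, and its edges}

Let $Z$ be a time-homogeneous Markov chain on $\Z_+^3$, with drift $\mu(z)=\E_z[Z_1-Z_0]$.

\begin{description}
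\item[(H)] \emph{Partial homogeneity.} For some integer $R\ge1$, the law of $Z_1-Z_0$ under $\P_z$ depends on $z$ only through $(z_1\wedge R,z_2\wedge R,z_3\wedge R)$. Each of these laws has finite support.
\end{description}
The \emph{interior law} is the one used when all coordinates are at least $R$. For a set of one or two coordinates, the \emph{induced chain} describes the motion of those coordinates when the remaining ones are at least $R$.
\begin{description}
\item[(D)] \emph{Zero drift.} The interior law has mean zero and positive-definite covariance $\Sigma$.
\item[(I)] \emph{Irreducibility.} The chain $Z$ and its six induced chains are irreducible. For each $i$, the $i$th coordinates of the possible interior steps generate $\Z$.
\end{description}

\paragraph{Faces.} Let $\mu_i(m)$ be the drift at points with $z_i=m$ and the other coordinates at least $R$. The chain induced on coordinate $i$ has zero drift outside a finite set, so it is recurrent. Let $\pi_i$ be its invariant measure with $\pi_i(0)=1$. The \emph{reflection vector} of face $i$ is
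\[ r_i=\frac{\bar\mu_i}{e_i\cdot\bar\mu_i},\qquad\text{where }\ \bar\mu_i=\sum_{m<R}\pi_i(m)\mu_i(m). \]
The denominator is positive, by Lemma~\ref{lem:face} below.

\paragraph{Edges.} Edge $k$ is the half-line $\{se_k:s>0\}$. Let $i,j$ be the other two indices. Take a linear map $\Theta:\R^2\to\mathbb C$ that turns the covariance of coordinates $(i,j)$ into the identity and sends the quadrant onto
\[ W=\{se^{\ii\theta}:s\ge0,\ 0\le\theta\le\varphi_0\},\qquad \varphi_0=\arccos\bigl(-\Sigma_{ij}/\sqrt{\Sigma_{ii}\Sigma_{jj}}\bigr). \]
For $r\in\R^3$, write $\bar r$ for the image under $\Theta$ of its coordinates $(i,j)$. Let $\varphi_1,\varphi_2\in(-\pi/2,\pi/2)$ be the angles between the transformed reflection vectors and the inward normals on the sides $\theta=0$ and $\theta=\varphi_0$, counted positive towards the apex. The \emph{index} of the edge is
\[ \alpha_k=(\varphi_1+\varphi_2)/\varphi_0 . \]
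It is the characteristic parameter of~\cite{cmw} for the chain induced on $\{i,j\}$. Our last assumption is
\begin{description}
\item[(N)] $\alpha_k\ne1$ for $k=1,2,3$.
\end{description}
The transformed reflection vectors have arguments $\pi/2+\varphi_1$ and $\varphi_0-\pi/2-\varphi_2$, which differ by $\pi+(\alpha_k-1)\varphi_0$. The comparison of this angle with $\pi$ is unaffected by $\Theta$. So, writing $r_{ij}=e_j\cdot r_i$,
\begin{equation}\label{eq:conducting}
\alpha_k>1\quad\Longleftrightarrow\quad r_{ij}<0,\quad r_{ji}<0,\quad r_{ij}r_{ji}>1,
\end{equation}
and (N) excludes only the case where $r_{ij},r_{ji}$ are negative with product $1$.

Call the edge \emph{conducting} if $\alpha_k>1$. By~\eqref{eq:conducting} there is then a unique linear form $t_k$ with
\[ t_k(e_k)=1,\qquad t_k(r_i)=t_k(r_j)=0. \]
We show in \S\ref{sec:edge} that the chain induced on $\{i,j\}$ is then recurrent. Let $\varpi$ be its invariant measure with $\varpi(0)=1$. The \emph{current} of the edge is
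\begin{equation}\label{eq:current}
v_k=\sum_{y\in\Z_+^2}\varpi(y)\,e_k\cdot\mu(y_1e_i+y_2e_j+Re_k).
\end{equation}
This series converges absolutely (Lemma~\ref{lem:current}), although $\varpi$ has infinite mass when $\alpha_k<2$. There are five types of edge:
\begin{center}
\begin{tabular}{lll}
\emph{thin} & $\alpha_k<1$ & \\
\emph{balanced} & $1<\alpha_k<2$ & $v_k=0$\\
\emph{stagnant} & $\alpha_k\ge2$ & $v_k=0$\\
\emph{inward} & $\alpha_k>1$ & $v_k<0$\\
\emph{outward} & $\alpha_k>1$ & $v_k>0$
\end{tabular}
\end{center}
An edge of one of the last three types is a \emph{trap}.

\subsection{Classification theorem and tail asymptotics}

Let $\tau=\inf\{n\ge1:Z_n=0\}$.

\begin{theorem}\label{thm:main}
Assume \textup{(H), (D), (I)} and \textup{(N)}. Let $\chi$ be the exponent defined in Proposition~\ref{prop:h} below, which is positive whenever there is a trap. Put $\chi_*=\chi\wedge1$ if some edge is stagnant, and $\chi_*=\chi$ otherwise.
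\begin{itemize}
\item[(i)] If some edge is outward, then $Z$ is transient. Almost surely there is an outward edge $k$ such that
\[ \lim_{n\to\infty}\frac{Z_n}{\|Z_n\|}=e_k,\qquad \lim_{n\to\infty}\frac{\log\|Z_n\|}{\log n}=\frac{\alpha_k\wedge2}{2}. \]
\item[(ii)] If no edge is outward, then $Z$ is transient if $\chi_*<0$, null recurrent if $0\le\chi_*\le2$, and positive recurrent if $\chi_*>2$.
\item[(iii)] Whenever $Z$ is recurrent,
\[ \lim_{n\to\infty}\frac{\log\P_0(\tau>n)}{\log n}=-\frac{\chi_*}{2}. \]
\end{itemize}
\end{theorem}

\begin{remarks}\label{rem:main}
(a) If at least one edge has a non-zero current, then $Z$ is recurrent if and only if no current is positive. There is no need to compute $\chi$.

(b) If $R=1$, then $r_i$ is proportional to the drift on face $i$, and applying $t_k$ to~\eqref{eq:mean} below gives $v_k=t_k(\mu(e_k))$. The criterion in (a) then consists of explicit algebraic inequalities for the drifts on the faces and axes. It does not involve $\Sigma$.

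(c) The theorem covers the critical cases $\chi=0$, $\chi=2$, $v_k=0$ and $\alpha_k=2$. It does not cover $\alpha_k=1$, where we expect the motion along the edge to exceed the diffusive scale by at most a logarithmic factor. Unlike~\cite{cmw}, we do not allow unbounded jumps.
\end{remarks}

We now define $\chi$. Let $K=\R_+^3$ and $\cA=\frac12\sum_{i,j}\Sigma_{ij}\partial_i\partial_j$, and let $\delta_k(x)$ be the distance from $x$ to edge $k$. Write $\alpha^+=\alpha\vee0$.

\begin{proposition}\label{prop:h}
There are $\chi\in\R$ and a continuous function $h$ on $K\setminus\{0\}$, smooth off the edges, with the following properties.
\begin{itemize}
\item[(i)] Off the edges, $\cA h=0$ in $K$ and $r_i\cdot\nabla h=0$ on $\{x_i=0\}$.
\item[(ii)] If $\chi\ne0$, then $h(sx)=s^\chi h(x)$ for $s>0$, and $h$ is zero on the traps and positive elsewhere. If $\chi=0$, then $h(sx)=h(x)+\log s$. If there is a trap, then $\chi>0$.
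\item[(iii)] As $x\to e_k$, we have $D^mh=O(\delta_k^{\lambda_k-m})$ for $m=2,3$. Here $\lambda_k\in(\alpha_k^+,1)$ for a thin edge and $\lambda_k\in(\alpha_k,2)$ for a balanced edge. For a trap, $\lambda_k\in(1,2)$ and also $h=O(\delta_k^{\lambda_k})$.
\end{itemize}
\end{proposition}

The proof of Theorem~\ref{thm:main} applies to any such pair $(\chi,h)$. It shows that the sign of $\chi$, and its value when positive, do not depend on the choice. We have no closed formula for $\chi$ in general.

\subsection{Organization of the rest of the paper}

In \S\ref{sec:edge} we study the walk near one edge. In \S\ref{sec:harmonic} we construct $h$. In \S\ref{sec:tails} we show that $h(Z)$ is a martingale up to polynomially small errors when observed on its natural scale, and deduce Theorem~\ref{thm:main}. Theorem~\ref{thm:example} is proved in \S\ref{sec:example}.

Positive constants $c,C$ may change from line to line. For whichever chain $X$ is under discussion, $Lf(x)=\E_xf(X_1)-f(x)$.

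\section{Correctors and motion along an edge}\label{sec:edge}

\subsection{Correctors at the faces}

A bounded change of position makes the drift near a face point exactly along its reflection vector.

\begin{lemma}\label{lem:face}
We have $e_i\cdot\bar\mu_i>0$. For all sufficiently small $\kappa>0$ there are $b_i>0$ and $\phi_i:\Z_+\to[1,\infty)^3$ such that, for the chain induced on coordinate $i$,
\[ \mu_i(m)+L\phi_i(m)=b_ie^{-\kappa m}r_i,\qquad \|\phi_i(m+1)-\phi_i(m)\|\le Ce^{-\kappa m}. \]
\end{lemma}

\begin{proof}
Let $U$ be the induced chain and $T$ its return time to $0$. Since $\pi_i(m)$ is the mean number of visits to $m$ in an excursion, $\E_0U_{T\wedge n}\to e_i\cdot\bar\mu_i$. With positive probability the excursion reaches some $m\ge R$. From there $U$ is a martingale until the time $\sigma$ at which it falls below $R$, so $\E_m[U_n;n<\sigma]\ge m-(R-1)\ge1$ for every $n$. Hence the limit is positive.

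Let $\varrho(m)=e^{-\kappa m}$. On $\{m\ge R\}$ we have $L\varrho=a\varrho$, where $a>0$ by Jensen's inequality. Thus $q=\varrho-a^{-1}L\varrho$ is supported in $\{m<R\}$. Dynkin's formula for $\varrho$ over an excursion gives $\pi_i(q)=\pi_i(\varrho)\in(0,\infty)$. Choose $b_i>0$ so that $f=\mu_i-b_iq\,r_i$ has $\pi_i(f)=0$. Let $\phi(m)$ be the expected sum of $f$ along the path from $m$, strictly before it hits $0$. Then $L\phi=-f$ everywhere, so $\phi_i=\phi+a^{-1}b_i\varrho\,r_i+\text{const}$ satisfies the required identity.

For $m\ge R$ we have $\phi(m)=\E\phi(m-J)$, where $J\in\{1,\dots,R\}$ is the strict descending ladder height of the $i$th coordinate of the interior walk. By (D) and (I), $-1$ is a sum of steps of that coordinate. Taking these steps in decreasing order shows that $\P(J=1)>0$. So the characteristic equation $\E z^{-J}=1$ has the simple root $1$, and all its other roots lie in the open unit disc. Therefore $\phi$ converges exponentially fast, at a rate independent of $\kappa$.
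\end{proof}

\subsection{The edge walk and its occupation times}

Fix an edge, say edge $3$, and drop its subscript from $\alpha,v,t$. Write $x=(y,x_3)$. The \emph{edge walk} $X=(Y,S)$ on $\Z_+^2\times\Z$ has at $(y,x_3)$ the increment law of $Z$ at $(y,R)$. We identify $Z$ with $X$ until the third coordinate falls below $R$. Put
\[ T_0=\inf\{n\ge0:Y_n=0\},\qquad T=\inf\{n\ge1:Y_n=0\},\qquad H=\sup_{n\le T}\|Y_n\|, \]
and define the following functions of $y$, for $\gamma\in\R$:
\[ d=1+\|y\|,\qquad \omega_i=b_ie^{-\kappa y_i},\qquad \omega=\omega_1+\omega_2,\qquad w_\gamma=d^{\gamma-2}+\omega d^{\gamma-1}. \]
The drift of $X$ is $O(\omega)$ and its jumps are bounded. Davis's martingale inequality therefore gives, for every stopping time $\sigma$,
\begin{equation}\label{eq:displacement}
\E\sup_{m\le\sigma}\|X_m-X_0\|\le C\,\E\sqrt\sigma+C\,\E\sum_{m<\sigma}\omega(Y_m).
\end{equation}

Set $\hat x=x+\phi_1(y_1)+\phi_2(y_2)$ and $\hat F(x)=F(\hat x)$. Applying Lemma~\ref{lem:face} to the smaller of $y_1,y_2$ gives
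\[ \E_x[\hat X_1-\hat x]=\omega_1r_1+\omega_2r_2+\cE(y),\qquad \|\cE(y)\|\le Ce^{-\kappa\|y\|}. \]
The second-moment matrix of this increment is $\Sigma+O(\omega)$. Along the segment from $\hat x$ to $\hat X_1$, the distance to the axis is comparable to $d$. Hence, if $|D^mF|\le A\|y\|^{\lambda-m}$ for $m=2,3$ on these segments, Taylor's theorem gives
\begin{equation}\label{eq:taylor}
L\hat F(x)=\cA F(\hat x)+(\omega_1r_1+\omega_2r_2+\cE)\cdot\nabla F(\hat x)+O(Aw_{\lambda-1}).
\end{equation}

Write $\Theta y=se^{\ii\theta}$, and regard functions of $y$ also as functions on $W$, where $2\cA$ becomes the Laplacian. For $\beta\ne0$ close to $\alpha$, let $\beta_l=\varphi_l+(\beta-\alpha)\varphi_0/2$ for $l=1,2$. The harmonic function $s^\beta\cos(\beta\theta-\beta_1)$ is positive on $W\setminus\{0\}$. Its derivative in the unit reflection direction on side $l$ is $\beta s^{\beta-1}\sin(\beta_l-\varphi_l)$. For $\gamma>0$, its power
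\[ g_{\gamma,\beta}=s^\gamma\cos^{\gamma/\beta}(\beta\theta-\beta_1) \]
therefore satisfies
\begin{equation}\label{eq:g}
\Delta g_{\gamma,\beta}=\gamma(\gamma-\beta)s^{\gamma-2}\cos^{\gamma/\beta-2}(\beta\theta-\beta_1),
\end{equation}
and $r_i\cdot\nabla g_{\gamma,\beta}$ has the sign of $\beta-\alpha$ on $\{y_i=0\}$.

For $\gamma\ne\alpha$, fix such a $\beta$ strictly between $\alpha$ and $\gamma$, and write $g_\gamma=g_{\gamma,\beta}$. Its Laplacian and both its oblique derivatives have the sign of $\gamma-\alpha$. The oblique derivative keeps its sign in a sector around face $i$, and outside that sector $\omega_i$ is exponentially small in $d$. So~\eqref{eq:taylor} yields
\begin{equation}\label{eq:Lg}
\operatorname{sgn}(\gamma-\alpha)\,L\hat g_\gamma\ge cw_\gamma\quad\text{outside a finite set of }y.
\end{equation}

\begin{lemma}\label{lem:occupation}
\textup{(a)} If $\gamma>\alpha^+$, there is a function $G$ on $\Z_+^2$ with $|G|\le Cd^\gamma$ and $LG\ge w_\gamma$ everywhere.

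\textup{(b)} If $0<\gamma<\alpha$, then $Y$ is recurrent, and
\[ \E_y\sum_{m<T_0}w_\gamma(Y_m)\le Cd(y)^\gamma,\qquad \varpi(w_\gamma)<\infty,\qquad \P_0(H\ge s)\le Cs^{-\gamma}. \]
\end{lemma}

\begin{proof}
(a) Choose $M$ so that the finite set $B=\{\hat g_\gamma\le M\}$ contains the exceptional set in~\eqref{eq:Lg}. Then $G_1=\hat g_\gamma\vee M$ has $LG_1\ge0$ on $B$ and $LG_1\ge cw_\gamma$ off $B$. Let $G_2(y)$ be the mean exit time from $B$. Then $LG_2=-1$ on $B$, and $LG_2$ has finite support. Take $G=C(G_1-\eta G_2)$, with $\eta$ small and $C$ large.

(b) By irreducibility, the number of visits to a finite set before $T_0$ has a geometric tail, uniformly in the starting point. So~\eqref{eq:Lg} gives, for bounded stopping times $\sigma\le T_0$,
\[ \E_y\hat g_\gamma(Y_\sigma)+c\,\E_y\sum_{m<\sigma}w_\gamma(Y_m)\le\hat g_\gamma(y)+C. \]
Since $\hat g_\gamma\asymp d^\gamma$, the three estimates follow. In particular $H<\infty$ a.s. An irreducible chain on $\Z_+^2$ cannot remain in a finite set for ever, so $T<\infty$ a.s.
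\end{proof}

\subsection{Conducting edges}

Let $\nu_n=\#\{m<n:Y_m=0\}$.

\begin{lemma}\label{lem:current}
Suppose that $\alpha>1$. Then~\eqref{eq:current} converges absolutely and, almost surely,
\[ X_n/\nu_n\to ve_3,\qquad \log\nu_n/\log n\to(\alpha\wedge2)/2. \]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:occupation}(b) with $\gamma=1$ gives $\varpi(\omega)<\infty$, and hence absolute convergence. For $0<\gamma<\alpha\wedge2$, the same lemma gives
\begin{equation}\label{eq:Ttail}
\P_0(T>s^2)\le\P_0(H\ge s)+s^{-2}\varpi\{\|y\|<s\}\le Cs^{-\gamma}.
\end{equation}
Thus $\E_0\sqrt T<\infty$, and by~\eqref{eq:displacement} the maximal displacement of $X$ in an excursion is integrable. Optional stopping gives
\begin{equation}\label{eq:mean}
\E_0[X_T-X_0]=\sum_y\varpi(y)\mu(y,R)=ve_3,
\end{equation}
where the first two coordinates vanish because $Y_T=Y_0$. The strong law for the excursions gives the first limit.

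By~\eqref{eq:Ttail}, $\E_0T^q<\infty$ for $0<q<(\alpha\wedge2)/2$. The total length of the first $j$ excursions is thus at most $(\sum_{l\le j}T_l^q)^{1/q}=O(j^{1/q})$, where $T_l$ denotes the length of the $l$th. This gives the lower bound in the second limit. The upper bound is trivial if $\alpha\ge2$, so let $\alpha<\gamma<2$. The function $\hat g_1\asymp d$ has bounded increments, so~\eqref{eq:Lg} gives $L(\hat g_1^2)\le C$ and $\E\,d(Y_n)^2=O(n)$. By Lemma~\ref{lem:occupation}(a), $\E\nu_n=O(\E\,d(Y_n)^\gamma)=O(n^{\gamma/2})$. Markov's inequality and the Borel--Cantelli lemma along $n=2^j$ complete the proof.
\end{proof}

\begin{lemma}\label{lem:martingale}
Suppose that $\alpha>1$ and $v=0$, and let $f=L\hat t=t(\cE)$. There is a bounded function $u$ on $\Z_+^2$ with $Lu=-f$. Consequently
\[ N_n=\hat t(X_n)+u(Y_n) \]
is a martingale with bounded increments, and $|N_n-S_n|\le Cd(Y_n)$. Moreover, $\Gamma(y)=\E_y(u(Y_1)-u(y))^2$ satisfies, for every stopping time $\sigma$,
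\begin{equation}\label{eq:Gamma}
\E\sum_{m<\sigma}\Gamma(Y_m)\le C+C\,\E\sum_{m<\sigma}\omega(Y_m).
\end{equation}
\end{lemma}

\begin{proof}
As in~\eqref{eq:mean}, $\varpi(f)=\E_0[\hat t(X_T)-\hat t(X_0)]=v=0$. The mean number of visits to $y'$ before $T_0$ is largest when $Y_0=y'$. It is then at most $Cd(y')/w_1(y')\le Cd(y')^2$, by Lemma~\ref{lem:occupation}(b). Since $f$ decays exponentially, $u(y)=\E_y\sum_{m<T_0}f(Y_m)$ is bounded. We have $Lu=-f$ off $0$ by the Markov property, and at $0$ because $\varpi(f)=0$. Finally, $\Gamma=L(u^2)+2uf$ and $|f|\le C\omega$, which gives~\eqref{eq:Gamma}.
\end{proof}

\section{The harmonic function}\label{sec:harmonic}

We prove Proposition~\ref{prop:h} by rounding the edges, solving the problem in the resulting smooth cone, and removing the rounding. We use three classical facts about linear uniformly elliptic equations with smooth coefficients and smooth oblique boundary conditions.
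\begin{itemize}
\item Local Schauder estimates hold up to the boundary~\cite[\S6.7]{gt}.
\item The strong maximum principle and Hopf's boundary lemma hold~\cite[\S3.2]{gt}.
\item On a bounded smooth domain there is a unique eigenvalue with a strictly positive eigenfunction. It is real and algebraically simple. No sign condition on the zeroth-order coefficients is needed~\cite[Theorem~12.1]{amann}.
\end{itemize}

\subsection{Rounded cones}

We describe the construction near edge $3$; the other edges are treated alike. Let $t=t_3$ if the edge is conducting, and $t(x)=x_3$ if it is thin. Use the coordinates $t$ and $\zeta=\Theta y/t\in W$ near the edge.

For a trap, fix $\lambda\in(1,\alpha\wedge2)$. Otherwise fix
\begin{equation}\label{eq:lambda}
\alpha^+<\lambda<\alpha+\pi/\varphi_0,
\end{equation}
with $\lambda<1$ for a thin edge and $\lambda<2$ for a balanced one. This is possible because $|\alpha|<\pi/\varphi_0$.

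Let $W_1\subset W\setminus\{0\}$ be a closed convex set with smooth boundary that agrees with $W$ in $\{|\zeta|\ge1\}$. Choose a smooth field $r:\partial W_1\to\R^3$ such that $r$ equals $r_1$ or $r_2$, as appropriate, for $|\zeta|\ge1$, and $\bar r$ points strictly into $W_1$. If the edge is conducting, require also that $t(r)\equiv0$.

Put $q=0$ unless the edge is a trap. For a trap, let $q\ge0$ be a smooth function on $\partial W_1$, not identically zero, vanishing for $|\zeta|\ge2$, and so large on $\{|\zeta|\le1\}$ that
\begin{equation}\label{eq:robin}
\bar r\cdot\nabla g_\lambda-qg_\lambda<0\quad\text{on all of }\partial W_1 .
\end{equation}

For small $\eps>0$, let $K_\eps$ be the cone obtained from $K$ by imposing $\zeta\in\eps W_1$ near each edge. On its boundary we impose $r_i\cdot\nabla F=0$ on face $i$ away from the edges, and
\begin{equation}\label{eq:bc}
r(\zeta/\eps)\cdot\nabla F=(\eps t)^{-1}q(\zeta/\eps)F
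\end{equation}
near each edge. These conditions are smooth and, for small $\eps$, oblique.

Suppose that $\cA F=0$, that $F$ satisfies these conditions, and that $x\cdot\nabla F=\chi F+b$ for constants $\chi,b$. Let $\psi(\zeta)$ be the restriction of $F$ to $\{t=1\}$. On that plane the derivative of $F$ in $t$, at fixed $y$, is $\dot\psi=\chi\psi+b-\zeta\cdot\nabla\psi$. This derivative is homogeneous of degree $\chi-1$. Hence, for constants $a\in\R^2$ and $a_0>0$ determined by $\Sigma$ and $t$,
\begin{equation}\label{eq:local}
\begin{aligned}
\Delta\psi+2a\cdot\nabla\dot\psi+a_0(\chi-1-\zeta\cdot\nabla)\dot\psi&=0&&\text{in the interior},\\
\bar r\cdot\nabla\psi+t(r)\dot\psi-\eps^{-1}q\psi&=0&&\text{on the boundary},
\end{aligned}
\end{equation}
with $r$ and $q$ evaluated at $\zeta/\eps$.

When $b=0$, call a function a \emph{strict subsolution} if both left-hand sides of~\eqref{eq:local} are positive, and a \emph{strict supersolution} if both are negative. A strict subsolution cannot have a local maximum of value zero, in the interior or on the boundary.

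\subsection{Solutions in the rounded cones}

For $\beta\in\R$, consider $\cA F=\Lambda(\one\cdot x)^{-2}F$ in $K_\eps$, with the boundary conditions above, for $F$ homogeneous of degree $\beta$. This is an eigenvalue problem on a smooth cross-section of $K_\eps$. Let $\Lambda(\beta)$ be its principal eigenvalue, with eigenfunction $F^\beta>0$ normalized by $F^\beta(\one)=1$. Both depend smoothly on $\beta$, by simplicity and the implicit function theorem.

If $\Lambda(\beta)\le0$, then $|\beta|\le C$, with $C$ independent of $\eps$. Indeed, $F^\beta$ is then positive and superharmonic in a fixed open cone about $\one$. Let $B$ be a closed ball in that cone. Brownian motion passes from $B$ to $2B$, and from $2B$ to $B$, without leaving the cone, with probability at least $c$. Comparing the minima of $F^\beta$ on these balls gives $c\le2^\beta\le1/c$.

If there is a trap, then $\Lambda(0)<0$. Otherwise $F^0$ would be subharmonic with non-negative inward oblique derivative, hence constant by Hopf's lemma, contrary to $q\not\equiv0$. So $\Lambda$ has a root $\chi_\eps>0$, and we let $F_\eps$ be a positive multiple of $F^{\chi_\eps}$.

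If there is no trap, then $\Lambda(0)=0$ and $F^0=1$. If $\Lambda'(0)\ne0$, there is a root $\chi_\eps\ne0$, and we let $F_\eps$ be a positive multiple of $(F^{\chi_\eps}-1)/\chi_\eps$. If $\Lambda'(0)=0$, we put $\chi_\eps=0$ and use $\partial_\beta F^\beta|_{\beta=0}$ instead.

In every case $\cA F_\eps=0$ and the boundary conditions hold. With a suitable choice of the multiple,
\begin{equation}\label{eq:normalization}
x\cdot\nabla F_\eps=\chi_\eps F_\eps+b_\eps>0,\qquad |\chi_\eps|\le C,\qquad b_\eps\ge0,\qquad b_\eps+\max_{\|x\|=1}|F_\eps|=1.
\end{equation}
If there is a trap, then $b_\eps=0$ and $F_\eps>0$. If there is none, then $F_\eps(\one)=0$.

\subsection{Uniform estimates at the edges}

\begin{lemma}\label{lem:uniform}
There are $s_0>0$ and $C$ such that, for small $\eps$ and $\zeta\in\eps W_1$ with $|\zeta|\le s_0$,
\[ \psi_\eps\le C|\zeta|^\lambda\ \text{ at a trap},\qquad |\nabla\psi_\eps|\le C|\zeta|^{\lambda-1}\ \text{ at any other edge}. \]
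\end{lemma}

\begin{proof}
At a trap, $\Delta g_\lambda\le-c|\zeta|^{\lambda-2}$, while the other interior terms in~\eqref{eq:local} are $O(|\zeta|^{\lambda-1})$. By~\eqref{eq:robin} and $t(r)=0$, the function $g_\lambda$ is a strict supersolution on $\{|\zeta|\le s_0\}$, for some $s_0$ independent of $\eps$. The maximum of $\psi_\eps/g_\lambda$ on this set is therefore attained on $\{|\zeta|=s_0\}$, where it is bounded.

For the other edges we use a blow-up argument, in the manner of~\cite{simon}. Let $M_\eps$ be the maximum of $|\zeta|^{1-\lambda}|\nabla\psi_\eps|$ over $\{|\zeta|\le s_0\}$, attained at $\zeta_\eps$, and let $s_\eps=|\zeta_\eps|$. Suppose that $M_\eps\to\infty$ along a sequence $\eps\to0$. Since $\psi_\eps$ is bounded, Schauder estimates force $s_\eps\to0$. As $0\notin W_1$, we may assume that $\eps/s_\eps\to\eta\in[0,\infty)$. Put
\[ f_\eps(\zeta)=\frac{\psi_\eps(s_\eps\zeta)-\psi_\eps(\zeta_\eps)}{M_\eps s_\eps^\lambda}. \]
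Then $|\nabla f_\eps|\le|\zeta|^{\lambda-1}$ for $|\zeta|\le s_0/s_\eps$, with equality at a point of the unit circle.

After this rescaling, the operators in~\eqref{eq:local} converge to $\Delta$ and $\bar r\cdot\nabla$. The source terms are $O(s_\eps^{2-\lambda}/M_\eps)$ in the interior and $t(r)\,O(s_\eps^{1-\lambda}/M_\eps)$ on the boundary. Both tend to zero, because $\lambda<2$, and either $\lambda<1$ or $t(r)=0$. By Schauder estimates, a subsequence converges locally in $C^2$ to a \emph{non-constant} harmonic function $f$ with $\bar r\cdot\nabla f=0$ on the boundary and $|\nabla f|\le|\zeta|^{\lambda-1}$. Its domain is $\eta W_1$ if $\eta>0$, and $W\setminus\{0\}$ if $\eta=0$.

For $|\zeta|>\eta$, the boundary conditions say that the holomorphic function
\[ G(\zeta)=e^{\ii\varphi_1}\zeta^{1-\alpha}(\partial_1f-\ii\,\partial_2f) \]
is real on both sides of $W$. By Schwarz reflection, $G=\sum_{m\in\Z}G_m\zeta^{m\pi/\varphi_0}$ with real coefficients. Since $|G|\le|\zeta|^{\lambda-\alpha}$ and $0<\lambda-\alpha<\pi/\varphi_0$ by~\eqref{eq:lambda}, we get $G_m=0$ for $m\ge1$. If $\eta=0$, the same bound near $0$ gives $G_m=0$ for $m\le0$, so $f$ is constant, a contradiction.

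If $\eta>0$, we integrate and use $\alpha<\pi/\varphi_0$ to obtain
\[ f=G_0\,\alpha^{-1}|\zeta|^\alpha\cos(\alpha\theta-\varphi_1)+\text{const}+o(1),\qquad|\zeta|\to\infty. \]
When $\alpha=0$, the first term is replaced by $G_0(\cos\varphi_1\log|\zeta|+\theta\sin\varphi_1)$. The cosines are bounded below by a positive constant, so $f$ has a limit in $[-\infty,\infty]$ at infinity. It therefore attains a global maximum or minimum on $\eta W_1$. By Hopf's lemma it is constant, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:h}]
By~\eqref{eq:normalization}, Lemma~\ref{lem:uniform} and Schauder estimates, along a subsequence $(\chi_\eps,b_\eps,F_\eps)$ converges to a triple $(\chi,b,F)$. The function $F$ satisfies~(i) and is continuous on $K\setminus\{0\}$. We have $x\cdot\nabla F=\chi F+b\ge0$, and Lemma~\ref{lem:uniform} ensures that $b+\max_{\|x\|=1}|F|=1$.

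At every edge $\psi-\psi(0)=O(|\zeta|^\lambda)$, with $\psi(0)=0$ at a trap. The function $\psi-\psi(0)$ satisfies~\eqref{eq:local} with $q=0$ and constant source terms, and the boundary source vanishes unless $\lambda<1$. Schauder estimates on dyadic annuli give $D^m\psi=O(|\zeta|^{\lambda-m})$ for $m=1,2,3$. As $\lambda<2$, this gives the bounds in~(iii) for $F$.

We need the following minimum principle. \emph{Let $\tilde F\ge0$ be a linear combination of $F$ and $1$ that is homogeneous of degree $\chi$. If $\tilde F$ vanishes at a point of $K\setminus\{0\}$ outside the traps, then $\tilde F\equiv0$.}

For a zero off the edges, this follows from the strong maximum principle and Hopf's lemma. Suppose instead that $\tilde F>0$ off the edges, and that its restriction $\tilde\psi$ has $\tilde\psi(0)=0$ at a thin or balanced edge. Take $\gamma\in(\alpha^+,\lambda)$. On a small sector $\{0<|\zeta|\le s_1\}$, both $g_\gamma$ and $g_\gamma-1<0$ are strict subsolutions; here we use that $\gamma<2$, and that $\gamma<1$ or $t(r)=0$. Choose $c>0$ with $cg_\gamma\le\tilde\psi$ on $\{|\zeta|=s_1\}$. If $(cg_\gamma-\tilde\psi)/(1-g_\gamma)$ had a positive maximum $M$ on the closed sector, the strict subsolution $cg_\gamma-\tilde\psi+M(g_\gamma-1)$ would have a zero maximum at a point with $0<|\zeta|<s_1$. Hence $\tilde\psi\ge cg_\gamma$, which contradicts $\tilde\psi=O(|\zeta|^\lambda)$. This proves the principle.

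If there is a trap, take $h=F$. It is non-negative and non-zero, hence positive off the traps. Also $\chi\ge0$. If $\chi=0$, the principle applied to $1-F$ would give $F\equiv1$, although $F=0$ on the trap. So $\chi>0$.

If there is no trap, then $F(\one)=0$, and $F$ is not constant, since otherwise $F=0$ and $b=0$. If $\chi\ne0$, take $h=\chi F+b$, which is homogeneous and, by the principle, positive. If $\chi=0$, then $b>0$, since otherwise the principle would apply to $F-\min F$. In this case take $h=F/b$.
\end{proof}

\section{Bounds on tails of passage times}\label{sec:tails}

\subsection{Overview of the proofs}

We observe $Z$ at a sequence of stopping times. From a point $z$ of large norm $n=\|z\|$, we run the walk until a time $\sigma$ that depends on $z$, and then repeat from $Z_\sigma$. The observed positions $\xi_0,\xi_1,\ldots$ form the \emph{skeleton}. For $z$ off the traps, let
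\[ \sigma=\inf\{m:\|Z_m-z\|\ge n/2,\text{ or }Z_m\text{ lies on a trap}\}. \]
For $z$ on an inward or stagnant edge, $\sigma$ is defined in \S\ref{sec:runs}. We show that off the traps $h(\xi)$ is nearly a martingale, with non-degenerate increments, so that its concave powers are supermartingales. On the inward and stagnant edges we show that the skeleton contracts.

All statements in \S\S\ref{sec:steps}--\ref{sec:runs} are for sufficiently large $n$. We use the standard fact that if an exit time has mean at most $Cn^2$ from every starting point, then its $q$th moment is $O(n^{2q})$ for every $q>0$.

\subsection{Increment estimates off the traps}\label{sec:steps}

Relabel the coordinates so that $z_3=n$. Up to time $\sigma$, the norm of $Z$ stays in $[n/3,2n)$, the walk agrees with the edge walk of edge $3$, and it meets no other edge.

If edge $3$ is a trap, let $a=0$ and $\lambda=1/2$. Otherwise let $a=\alpha^+$ and $\lambda=\lambda_3$. Thus $a<\lambda<2$, and $\lambda<1$ unless the edge is balanced. We have
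\begin{equation}\label{eq:occ}
\E\sum_{m<\sigma}w_\gamma(Y_m)\le C_\gamma n^\gamma\quad\text{for every }\gamma>a.
\end{equation}
For a trap this follows from Lemma~\ref{lem:occupation}(b), using $w_\gamma=d^{\gamma-1}w_1$ when $\gamma>1$. Otherwise it follows from Lemma~\ref{lem:occupation}(a). The bound holds from every starting point in the box. Since $w_2\ge1$, we get $\E\sigma^q=O(n^{2q})$ for all $q>0$.

\begin{proposition}\label{prop:step}
There is $\delta>0$ such that $|\E_zh(Z_\sigma)-h(z)|\le Cn^{\chi-\delta}$ for $z$ off the traps.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:h} and scaling, $|D^mh|\le A\|y\|^{\lambda-m}$ for $m=2,3$ on the set $\{x\in K:x_3\ge n/4,\ \|x\|\le3n\}$, where $A=Cn^{\chi-\lambda}$. Integrating $D^2h$ along a circular arc about the axis, from $\hat x$ to face $i$, gives $|r_i\cdot\nabla h(\hat x)|\le CA(1+y_i)d^{\lambda-2}$. Considering separately $y_i\le d^{1/2}$ and $y_i>d^{1/2}$, we see that $(1+y_i)\omega_i\le C(\omega d^{1/2}+d^{-1/2})$. Hence
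\[ \omega_i\,|r_i\cdot\nabla h(\hat x)|\le CAw_{\lambda-1/2}. \]
Integrating $D^2h$ radially in $y$ gives
\begin{equation}\label{eq:gradient}
\nabla h(\hat x)=\Phi(x_3)\nabla t+O(Ad^{\lambda-1}),
\end{equation}
where $\Phi=0$ if $\lambda<1$. For a balanced edge, $\nabla h$ extends continuously to the axis. There it is orthogonal to $r_1$ and $r_2$, hence parallel to $\nabla t$, and $\Phi(s)=\frac{\mathrm d}{\mathrm ds}h(se_3)$ is a multiple of $s^{\chi-1}$. The same integration gives $|h(\hat x)-h(x)|\le Cn^{\chi-(\lambda\wedge1)}$, so it suffices to estimate the increment of $\hat h$.

By~\eqref{eq:taylor} and~\eqref{eq:gradient}, with $f=t(\cE)$,
\[ L\hat h(x)=\Phi(x_3)f(y)+O(Aw_{\lambda-1/2}). \]
Choose $\gamma$ with $a\vee(\lambda-\frac12)<\gamma<\lambda$. By~\eqref{eq:occ}, the expected sum of the error terms up to time $\sigma$ is $O(n^{\chi-\lambda+\gamma})$. This finishes the proof unless the edge is balanced.

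For a balanced edge, $1<\gamma<2$, and we sum by parts using Lemma~\ref{lem:martingale}. Since $|L\Phi|\le C(n^{\chi-3}+n^{\chi-2}\omega)$ and $Lu=-f$,
\[ L(\Phi u)=-\Phi f+O\bigl(n^{\chi-3}+n^{\chi-2}\omega+n^{\chi-2}\Gamma^{1/2}\bigr). \]
By~\eqref{eq:occ} and~\eqref{eq:Gamma}, the expected sums of $\omega$ and of $\Gamma$ up to time $\sigma$ are $O(n^\gamma)$. By the Cauchy--Schwarz inequality, that of $\Gamma^{1/2}$ is $O(n^{1+\gamma/2})$. As $|\Phi u|\le Cn^{\chi-1}$, Dynkin's formula gives
\[ \Bigl|\E\sum_{m<\sigma}\Phi(S_m)f(Y_m)\Bigr|\le Cn^\chi\bigl(n^{-1}+n^{\gamma-2}+n^{\gamma/2-1}\bigr).\qedhere \]
\end{proof}

For $0<\eta<1/4$, call $z$ \emph{$\eta$-clear} if its distance from every trap, in the maximum norm, is at least $\eta\|z\|$. Let $D_n=\{x:\|x-n\one\|\le n/4\}$.

\begin{lemma}\label{lem:clear}
Let $z$ lie off the traps.

\textup{(a)} If $z$ is not $\eta$-clear, then $\P_z(Z_\sigma\text{ is not on a trap})\le C\eta^{1/2}$, with $C$ independent of $\eta$.

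\textup{(b)} There is $c_\eta>0$ such that, if $z$ is $\eta$-clear, each of the following has probability at least $c_\eta$: that $|h(Z_\sigma)-h(z)|\ge c_\eta n^\chi$, and that $Z$ visits $D_n$ before the origin.
\end{lemma}

\begin{proof}
(a) Here edge $3$ is a trap and $d(y)\le2\eta n$. By Lemma~\ref{lem:occupation}(b), the expected sum of $w_1=d^{-1}+\omega$ up to time $\sigma$ is at most $C\eta n$. Hence $\E\sigma\le C\eta n^2$, and~\eqref{eq:displacement} gives $\E\|Z_\sigma-z\|\le C\eta^{1/2}n$. Apply Markov's inequality.

(b) We move the walk off the edge, and then off the faces. Let $\eta_1\le\eta$. If $\|y\|<\eta_1n$, then edge $3$ is not a trap, and we run the edge walk until $\|Y\|\ge\eta_1n$. By Lemma~\ref{lem:occupation}(a) with $\gamma=2$, this takes mean time at most $C\eta_1^2n^2$. The mean maximal displacement is at most $C\eta_1n$. For a thin edge this follows from~\eqref{eq:displacement} and Lemma~\ref{lem:occupation}(a) with $\gamma=1$. For a balanced edge it follows from Doob's inequality for $N$. Fix $\eta_1$ so that the displacement is at most $\eta n/4$ with probability at least $1/2$.

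Now, say, $Y_2\ge\eta_1n$. Continue until $Y_1\ge\eta_2n$ or the walk has moved a further distance $\eta_1n/4$, where $\eta_2<\eta_1/2$. During this stage $Y_1$ follows the chain induced on coordinate $1$, and $\omega\le C\omega_1$. By Lemma~\ref{lem:face}, the function $p(y_1)=y_1+e_1\cdot\phi_1(y_1)\ge1$ satisfies
\[ Lp=\omega_1,\qquad L(p^2)\ge2\omega_1+(\Sigma_{11}-C\omega_1)^+\ge c. \]
So the stage has mean duration at most $C\eta_2^2n^2$, and the expected sum of $\omega$ is at most $C\eta_2n$. By~\eqref{eq:displacement}, if $\eta_2$ is small, the stage ends with $Y_1\ge\eta_2n$ with probability at least $1/2$.

Thus, with probability at least $1/4$, the walk reaches before time $\sigma$ a point $z'$ with $\|z'-z\|\le n/4$ and all coordinates at least $\eta_2n$. By Donsker's theorem, $Z/n$ then follows any prescribed segment in the open octant, to any prescribed accuracy, with probability bounded below, uniformly over compact families of segments. Following the segment from $z'$ to $n\one$ gives the second assertion. Following the ray through $z'$ outwards or inwards until time $\sigma$ changes $h$ by at least $cn^\chi$, in opposite directions, by Proposition~\ref{prop:h}(ii). In one of these two cases $|h(Z_\sigma)-h(z)|\ge cn^\chi$.
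\end{proof}

Suppose that $\chi\ne0$ and $0<p<1$. At an $\eta$-clear point, $h(z)\asymp n^\chi$ and $0\le h(Z_\sigma)\le Cn^\chi$. Writing $\Delta h=h(Z_\sigma)-h(z)$, concavity gives
\[ h(Z_\sigma)^p\le h(z)^p+p\,h(z)^{p-1}\Delta h-cn^{(p-2)\chi}(\Delta h)^2. \]
So Proposition~\ref{prop:step} and Lemma~\ref{lem:clear}(b) imply
\begin{equation}\label{eq:jensen}
\E_zh(Z_\sigma)^p\le h(z)^p-c_{\eta,p}\,n^{p\chi}\quad\text{for $\eta$-clear }z.
\end{equation}

\subsection{Increment estimates on the traps}\label{sec:runs}

Suppose that edge $3$ is inward or stagnant. For $z=ne_3$, let $\sigma$ be the exit time from the box
\[ \{x:\|y\|<n/M,\ n/M<x_3<Mn\}, \]
where $M$ is a large constant.

\begin{lemma}\label{lem:run}
For every sufficiently large $M$, the following hold as $n\to\infty$.

\textup{(a)} $\E_z\sigma^q=O(n^{2q})$ for every $q>0$, and $\P_z(\|Y_\sigma\|\ge n/M)\to0$.

\textup{(b)} For an inward edge, $\P_z(S_\sigma\ge Mn)\to0$.

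\textup{(c)} For a stagnant edge, $\frac1{2M}\le\P_z(S_\sigma\ge Mn)\le\frac2M$ and $\P_z(\sigma\ge cn^2)\ge\frac12$.
\end{lemma}

\begin{proof}
Split the path at its visits to $\{y=0\}$. By Lemma~\ref{lem:occupation}(b), from any point of the box,
\begin{equation}\label{eq:wald}
\E\sum_{m<\sigma}w_1(Y_m)\le Cn+C\,\E\nu_\sigma.
\end{equation}
The values of $S$ at these visits form a random walk with mean step $v$, which stays in an interval of length $Mn$ before time $\sigma$.

\emph{Inward edge.} As $v\ne0$, the law of large numbers gives $\E\nu_\sigma=O(n)$. Since $w_1\ge c/n$ in the box,~\eqref{eq:wald} gives $\E\sigma=O(n^2)$, and so the moment bounds hold. By Lemma~\ref{lem:current}, almost surely $S_m\to-\infty$ and $\|Y_m\|=o(|S_m-S_0|)$. The law of $X-z$ does not depend on $n$. So the remaining assertions of (a) and (b) follow.

\emph{Stagnant edge.} The embedded random walk is non-degenerate. Indeed, by (D) the interior steps generate, as a semigroup, a subgroup of $\Z^3$ of rank $3$. Some sequence of them therefore adds up to a non-zero multiple of $e_3$, and it can be inserted in any excursion that goes far enough into the interior. By the Kolmogorov--Rogozin inequality, a non-degenerate random walk lies in a given interval of length $\ell\ge1$ after $j$ steps with probability $O(\ell j^{-1/2})$. Hence $\E\nu_\sigma=O(n^2)$.

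By~\eqref{eq:wald} and~\eqref{eq:Gamma}, the expected sums of $\omega$ and $\Gamma$ up to time $\sigma$ are $O(n^2)$. Also
\[ c-C\omega(y)\le\E_x\bigl(\hat t(X_1)-\hat t(x)\bigr)^2\le2\,\E_x(N_1-N_0)^2+2\Gamma(y). \]
The martingale $N$ is $O(n)$ up to time $\sigma$. Summing the last display therefore gives $\E\sigma=O(n^2)$, and the moment bounds follow.

To bound the probability of exit through the side of the box, let
\[ \ell(s)=\E_0\bigl[T\wedge\inf\{m:\|Y_m\|\ge s\}\bigr]. \]
We claim that
\begin{equation}\label{eq:claim}
s^2\,\P_0(H\ge s)=o(\ell(s))\quad\text{as }s\to\infty.
\end{equation}
Suppose first that $\E_0T<\infty$. The process $\hat g_1(Y)$ has bounded increments, and negative drift outside a finite set. So $H$ is at most a constant times the sum of the maximum of its martingale part and the number of visits to that set (which we take to contain $0$). Both are square integrable, so $\E_0H^2<\infty$, and~\eqref{eq:claim} holds.

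Suppose next that $\E_0T=\infty$. Then $\ell(s)\to\infty$, and $\alpha=2$ by Lemma~\ref{lem:occupation}(b). For $\beta<2$ close to $2$, the function $g_{2,\beta}$ has negative oblique derivatives. By~\eqref{eq:g} it satisfies $g_{2,\beta}\ge c\|y\|^2$ and $\cA g_{2,\beta}\le C(2-\beta)$, with $c,C$ independent of $\beta$. By~\eqref{eq:taylor}, $L\hat g_{2,\beta}\le C(2-\beta)$ outside a finite set depending on $\beta$. Optional stopping gives
\[ cs^2\,\P_0(H\ge s)\le C(2-\beta)\ell(s)+C_\beta. \]
Letting $s\to\infty$ and then $\beta\uparrow2$ proves~\eqref{eq:claim}.

Now take $s=n/M$, and consider the excursions begun before time $\sigma$, each cut off on reaching level $s$. Their total length has mean $\ell(s)\E\nu_\sigma$. Only the last can continue beyond $\sigma$, and it does so for mean time $O(n^2)$, by Lemma~\ref{lem:occupation}(b). Thus $\ell(s)\E\nu_\sigma=O(n^2)$, and
\[ \P_z(\|Y_\sigma\|\ge s)\le\P_0(H\ge s)\,\E\nu_\sigma\to0 \]
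by~\eqref{eq:claim}. This proves (a).

Finally, optional stopping for $N$ gives $|\E_zS_\sigma-n|\le C(1+n/M)$, with $C$ independent of $M$. Together with (a), this gives both bounds on $\P_z(S_\sigma\ge Mn)$. With probability tending to $1$ we have $|N_\sigma-N_0|\ge n/2$. Since $N$ has bounded increments, Doob's inequality gives the last assertion of (c).
\end{proof}

\begin{proposition}\label{prop:V}
Suppose that $0<\beta<\chi$. There are a function $V(z)\asymp\|z\|^\beta$ and constants $c>0$, $M$ and $n_0$ such that
\begin{equation}\label{eq:drift}
\E_zV(Z_\sigma)\le(1-c)V(z)
\end{equation}
for all $z$ with $\|z\|>n_0$ that lie off the traps or on an inward edge. If $\beta<1$, then~\eqref{eq:drift} also holds on the stagnant edges.
\end{proposition}

\begin{proof}
Let $p=\beta/\chi$. Put $V=h^p+\eps\|z\|^\beta$ off the traps, and $V=\eps2^{-\beta-2}\|z\|^\beta$ on them. Choose $\eta$ so that the bound in Lemma~\ref{lem:clear}(a) is at most $2^{-\beta-2}$.

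If $z$ is off the traps but not $\eta$-clear, then Jensen's inequality and Proposition~\ref{prop:step} give
\[ \E_zV(Z_\sigma)\le h(z)^p+o(n^\beta)+\eps n^\beta/2. \]
If $z$ is $\eta$-clear, then~\eqref{eq:jensen} gives
\[ \E_zV(Z_\sigma)\le h(z)^p-c_{\eta,p}\,n^\beta+\eps(2n)^\beta. \]
Fixing $\eps=2^{-\beta}c_{\eta,p}$, we obtain~\eqref{eq:drift} in both cases.

By Lemma~\ref{lem:run}, $\limsup n^{-\beta}\E_z\|Z_\sigma\|^\beta$ is at most $M^{-\beta}$ on an inward edge, and at most $M^{-\beta}+2M^{\beta-1}$ on a stagnant edge. It remains to take $M$ large.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B=\{z:\|z\|\le n_0\}$, with $n_0$ sufficiently large. We always stop the skeleton when it enters $B$.

\emph{Step 1: an outward edge.} Let $O$ be the shift-invariant event described in~(i). By Lemma~\ref{lem:current}, the edge walk of an outward edge has the stated asymptotics, and $\inf_m(S_m-S_0)>-\infty$ a.s. So $\P_z(O)\ge1/2$ for $z$ far enough along an outward edge. By irreducibility, $\P_z(O)>0$ for every $z$. Proposition~\ref{prop:V}, with $\beta<\chi\wedge1$, shows that the skeleton a.s.\ reaches $B$ or an outward edge. Hence $\inf_z\P_z(O)>0$, and L\'evy's zero--one law gives $\P_z(O)=1$. This proves~(i). From now on no edge is outward.

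\emph{Step 2: $\chi<0$.} There are no traps, so every point is clear. By~\eqref{eq:jensen}, $h(\xi)^{1/2}$ is a positive supermartingale. Since $h\to0$ at infinity, a skeleton started far away avoids $B$ with positive probability. On that event $Z$ never visits the origin, so $Z$ is transient.

\emph{Step 3: $\chi=0$.} Again there are no traps, and $h(z)=\log\|z\|+O(1)$. The increment $h(Z_\sigma)-h(z)$ is bounded. By Proposition~\ref{prop:step} and Lemma~\ref{lem:clear}(b), it has mean $O(\|z\|^{-\delta})$ and second moment at least $c$. By Taylor's theorem, $h(\xi)^{1/2}$ is a supermartingale and $h(\xi)^2$ is a submartingale.

The first property shows that the skeleton is a.s.\ bounded. As $Z$ cannot stay in a finite set for ever, the skeleton enters $B$, and so $Z$ is recurrent. The second shows, by optional stopping, that a skeleton started from a fixed distant point reaches norm $n$ with probability at least $c/\log^2n$. By Lemma~\ref{lem:clear}(b) and Donsker's theorem, the walk then avoids the origin for $n^2$ steps with probability at least $c$. Irreducibility gives $\P_0(\tau>n^2)\ge c/\log^2n$. This proves (ii) and (iii) for $\chi=0$.

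\emph{Step 4: upper bound for $\chi>0$.} Let $0<\beta<\chi_*$ and $q=\beta/2$. Let $\sigma_m$ be the duration of the step taken from $\xi_m$, with $\sigma_m=0$ once the skeleton has stopped. The moment bounds for $\sigma$ and~\eqref{eq:drift} give
\[ \E_z\sigma_m^q\le C\,\E_z[V(\xi_m);\xi_m\notin B]\le C(1-c)^mV(z). \]
Sum over $m$, using Minkowski's inequality if $q\ge1$ and subadditivity otherwise. The hitting time of $B$ thus has a finite $q$th moment from every starting point. The number of returns to $B$ before $\tau$ has a geometric tail, so the same summation gives
\begin{equation}\label{eq:upper}
\E_0\tau^q<\infty\quad\text{for every }q\in(0,\chi_*/2).
\end{equation}

\emph{Step 5: lower bound for $\chi>0$.} We prove the bound
\begin{equation}\label{eq:lower}
\P_0(\tau>n^2)\ge cn^{-\chi},
\end{equation}
with no loss in the exponent, as is needed when $\chi=2$. In this step we also stop the skeleton on the traps. We may assume that $\delta<\chi$. Proposition~\ref{prop:V} with $\beta=\chi-\delta$ shows that the expected sum of $\|\xi_m\|^{\chi-\delta}$ before stopping is at most $C\|z\|^{\chi-\delta}$. Let $p(n)$ be the probability that the skeleton reaches norm at least $n$. Summing the errors in Proposition~\ref{prop:step}, we obtain, for $n>\|z\|$,
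\[ h(z)-C\|z\|^{\chi-\delta}\le Cn_0^\chi+Cn^\chi p(n). \]
Fix $z$ to be a large multiple of $\one$. Then $p(n)\ge cn^{-\chi}$.

We must show that a fixed fraction of this probability is not lost to the traps. Let $p_\eta(n)$ be the probability that the skeleton reaches norm at least $n$, and first does so at an $\eta$-clear point. A step less than doubles the norm. So Lemma~\ref{lem:clear}(a) gives, with $\eps=C\eta^{1/2}$,
\begin{equation}\label{eq:recursion}
p(4n)\le p_\eta(n)+\eps\,p(n)\quad\text{for }n\ge n_1,
\end{equation}
where $n_1$ is a large constant depending on $\eta$.

By Donsker's theorem there is $c_0>0$, independent of $\eta$, with the following property for large $s$. From any point of $D_s$, the walk reaches $D_{4s}$ before the origin with probability at least $c_0$, and it avoids the origin for $s^2$ steps with probability at least $c_0$. With Lemma~\ref{lem:clear}(b), this gives
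\[ \P_z(\tau>n^2)\ge c_\eta c_0^{\,j+1}p_\eta(4^{-j}n)\quad\text{whenever }4^{-j}n\ge n_1. \]
Choose $\eta$ so that $\eps<\min(c_0/2,4^{-\chi})$, and let $J$ be the largest such $j$. Iterating~\eqref{eq:recursion},
\[ cn^{-\chi}\le p(n)\le\sum_{j=1}^J\eps^{j-1}p_\eta(4^{-j}n)+\eps^J\le C\,\P_z(\tau>n^2)+o(n^{-\chi}). \]
Irreducibility now gives~\eqref{eq:lower}.

\emph{Step 6: lower bound from a stagnant edge.} Start on the edge at a large height $n$, and take $M$ large. By Lemma~\ref{lem:run}(c), with probability at least $1/(2M)$ the walk reaches height $Mn$ at a point that is not $2M^{-2}$-clear. By Lemma~\ref{lem:clear}(a), with conditional probability at least $1/2$ it then arrives on the edge at height at least $Mn/3$. Repeating this $j$ times and using the last assertion of Lemma~\ref{lem:run}(c), we obtain
\[ \P_0\bigl(\tau\ge c(M/3)^{2j}\bigr)\ge c(4M)^{-j}. \]
Since $M$ is arbitrary, $\liminf_{n\to\infty}\log\P_0(\tau>n)/\log n\ge-1/2$.

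Steps 4--6 prove (iii) for $\chi>0$. By~\eqref{eq:upper}, $Z$ is recurrent when $\chi>0$, and positive recurrent when $\chi_*>2$. If $0<\chi_*\le2$, then $\E_0\tau=\infty$, by Step~6 if some edge is stagnant and by~\eqref{eq:lower} otherwise. This completes the proof of (ii).
\end{proof}

In Step~5, the inequality~\eqref{eq:drift} also gives $p(n)=O(n^{-\beta})$ for any given $\beta<\chi$, once $n_0$ is large enough. The definition of $p(n)$ does not involve $h$, so a positive value of $\chi$ is determined by the walk. The sign of $\chi$ is determined by Theorem~\ref{thm:main} when there is no trap, and is positive otherwise.

\section{Proof for the example}\label{sec:example}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Hypotheses (H), (D) and (I) hold with $R=1$, with $\Sigma$ a multiple of the identity, and with $r_i=e_i-2e_j-2e_k$. For every edge, $\varphi_0=\pi/2$ and $\varphi_1=\varphi_2=\arctan2$. Hence $\alpha_k=\frac4\pi\arctan2\in(1,2)$, and (N) holds. We have $t_k(x)=x_k-2(x_i+x_j)$, so Remark~\ref{rem:main}(b) gives
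\[ v_k=t_k\Bigl(\frac{e_i+e_j+(b-1)e_k}{b+3}\Bigr)=\frac{b-5}{b+3}. \]
For $b>5$ all three edges are outward, and Theorem~\ref{thm:main}(i) applies.

For $b<5$ all three are inward, so $\chi_*=\chi>0$, and we must show that $\chi>2$. The polynomial $Q=x_1x_2+x_2x_3+x_3x_1$ is harmonic and positive on $K$ off the axes, and $r_i\cdot\nabla Q=-(x_j+x_k)$ on face $i$. Suppose that $\chi\le2$. Then $Q^{\chi/2}$ is superharmonic, with strictly negative oblique derivatives.

The ratio $h/Q^{\chi/2}$ is homogeneous of degree zero. It tends to zero at the edges, by Proposition~\ref{prop:h}(iii), because $\lambda_k>1\ge\chi/2$. So it attains a positive maximum $M$ off the edges. The function $MQ^{\chi/2}-h$ is then non-negative and superharmonic, has strictly negative oblique derivatives, and has a zero off the edges. A zero on a face contradicts the sign of the oblique derivative. An interior zero forces the function to vanish identically, which gives the same contradiction. Hence $\chi>2$, and $Z$ is positive recurrent by Theorem~\ref{thm:main}(ii).
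\end{proof}

\begin{thebibliography}{99}

\bibitem{amann} H. Amann, Dual semigroups and second order linear elliptic boundary value problems. \emph{Israel J. Math.} \textbf{45} (1983), 225--254.

\bibitem{aim} S. Aspandiiarov, R. Iasnogorodski and M. Menshikov, Passage-time moments for nonnegative stochastic processes and an application to reflected random walks in a quadrant. \emph{Ann. Probab.} \textbf{24} (1996), 932--960.

\bibitem{afm} I. M. Asymont, G. Fayolle and M. V. Menshikov, Random walks in a quarter plane with zero drifts: transience and recurrence. \emph{J. Appl. Probab.} \textbf{32} (1995), 941--955.

\bibitem{cmw} C. da Costa, M. Menshikov and A. Wade, Passage-times for partially-homogeneous reflected random walks on the quadrant. \emph{Electron. J. Probab.} \textbf{30} (2025), no.~55.

\bibitem{fayolle} G. Fayolle, On random walks arising in queueing systems: ergodicity and transience via quadratic forms as Lyapounov functions, I. \emph{Queueing Systems} \textbf{5} (1989), 167--184.

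\bibitem{fmm92} G. Fayolle, V. A. Malyshev and M. V. Menshikov, Random walks in a quarter plane with zero drifts, I. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{28} (1992), 179--194.

\bibitem{fmm} G. Fayolle, V. A. Malyshev and M. V. Menshikov, \emph{Topics in the Constructive Theory of Countable Markov Chains}. Cambridge University Press, 1995.

\bibitem{gt} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed. Springer, 1983.

\bibitem{hmmw} O. Hryniv, I. M. MacPhee, M. V. Menshikov and A. R. Wade, Non-homogeneous random walks with non-integrable increments and heavy-tailed random walks on strips. \emph{Electron. J. Probab.} \textbf{17} (2012); arXiv:1109.6453.

\bibitem{kw} Y. Kwon and R. J. Williams, Reflected Brownian motion in a cone with radially homogeneous reflection field. \emph{Trans. Amer. Math. Soc.} \textbf{327} (1991), 739--780.

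\bibitem{mm79} V. A. Malyshev and M. V. Menshikov, Ergodicity, continuity and analyticity of countable Markov chains. \emph{Trudy Moskov. Mat. Obshch.} \textbf{39} (1979), 3--48.

\bibitem{men74} M. V. Menshikov, Ergodicity and transience conditions for random walks in the positive octant of space. \emph{Dokl. Akad. Nauk SSSR} \textbf{217} (1974), 755--758.

\bibitem{mp} M. Menshikov and D. Petritis, Markov chains in a wedge with excitable boundaries. In \emph{Analytic Methods in Applied Probability}, Amer. Math. Soc. Transl. Ser.~2, vol.~207, 2002, 141--164.

\bibitem{popov} S. Popov, Recurrence and transience of open Jackson networks with balanced nodes. Preprint (2026), arXiv:2609.31183.

\bibitem{simon} L. Simon, Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations} \textbf{5} (1997), 391--407.

\bibitem{tw} L. M. Taylor and R. J. Williams, Existence and uniqueness of semimartingale reflecting Brownian motions in an orthant. \emph{Probab. Theory Related Fields} \textbf{96} (1993), 283--317.

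\bibitem{vw} S. R. S. Varadhan and R. J. Williams, Brownian motion in a wedge with oblique reflection. \emph{Comm. Pure Appl. Math.} \textbf{38} (1985), 405--443.

\bibitem{w85} R. J. Williams, Reflected Brownian motion in a wedge: semimartingale property. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{69} (1985), 161--176.

\bibitem{w87} R. J. Williams, Local time and excursions of reflected Brownian motion in a wedge. \emph{Publ. Res. Inst. Math. Sci.} \textbf{23} (1987), 297--319.

\end{thebibliography}

\end{document}
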